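\documentclass[a4paper,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}\newcommand{\bR}{\mathbb R}\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}\newcommand{\OO}{\mathcal O}
\newcommand{\alg}{{\rm alg}}\newcommand{\cyc}{{\rm cyc}}\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\loc}{loc}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newenvironment{pro}[1][Proof]{{\it #1:} }{\hfill$\square$\medskip}
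\numberwithin{equation}{section}

\begin{document}

\title{On birational Galois sections over cyclotomic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quotation}
\noindent\small{\bf Abstract} --- We prove the birational section conjecture over the cyclotomic $\bZ_p$-extension of $\bQ$, and more generally over every real abelian extension of $\bQ$ in which only finitely many primes ramify. Over such a field every Galois section of a function field, in any dimension, is cuspidal at a rational place.
\end{quotation}

\setcounter{tocdepth}{1}{\scriptsize\tableofcontents}

\section{Introduction}

\subsection{The birational section conjecture}
Let $X$ be a smooth, projective, geometrically connected curve over a field $L$ of characteristic $0$. The fundamental group extensions of the open subsets of $X$ have the limit
\begin{equation}\label{eq:bir}
1\to \Gal_{L^\alg(X)}\to \Gal_{L(X)}\to \Gal_L\to 1,
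\end{equation}
in which every point of $X$ has become a cusp. The decomposition group at $x\in X(L)$ is a split extension of $\Gal_L$ by $\hat\bZ(1)$. Its sections are called \textbf{cuspidal} at $x$. Up to conjugation they form a torsor under $\widehat{L^\ast}=\varprojlim L^\ast/(L^\ast)^n$, the \textbf{packet} of $x$, see \cite{St08}.

\begin{conj}[Grothendieck]\label{conj}
If $L$ is finitely generated over $\bQ$, then every section of (\ref{eq:bir}) is cuspidal at a unique rational point.
\end{conj}

The analogue over $p$-adic local fields is a theorem of Koenigsmann \cite{Ko}, carried to higher dimension by Stix \cite{St13}. A proof of the $p$-adic conjecture for $\pi_1(X)$ itself has been announced in \cite{OAI}. Over number fields, Stoll \cite{Sto} treats curves that map nontrivially to an abelian variety with finite Mordell--Weil and Tate--Shafarevich groups, and Bresciani \cite{Br} treats sections that lift birationally after a variable is adjoined to $L$. Hoshi \cite{Ho}, Stix \cite{St15} and Steklov \cite{Ste} pull back the Tate module of the Legendre family along a section. The obstacle on that route is that the resulting representation may ramify at infinitely many primes.

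\subsection{Base fields of infinite degree}
One lesson of \cite{St08} is that reconstruction theorems for curves survive over fields as large as $\bQ^{\rm ab}$. The conclusion of Conjecture \ref{conj} fails over $\bQ^{\rm ab}$: its absolute Galois group is projective, so (\ref{eq:bir}) always splits, although there are curves without $\bQ^{\rm ab}$-points. We show that the conclusion does hold over real cyclotomic towers.

Call $F/L$ a \textbf{section field} if the restriction $\Gal_F\to\Gal_L$ is bijective. The fixed field of a section of (\ref{eq:bir}) is an example. A \textbf{rational place} of $F/L$ is a place $F\to L\cup\{\infty\}$ that is the identity on $L$.

\begin{thm}\label{thm:main}
Let $L$ be a real abelian extension of $\bQ$, possibly of infinite degree, in which only finitely many primes ramify. Then every section field $F/L$ has a unique rational place. Its valuation is henselian with divisible value group.
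\end{thm}

\begin{cor}\label{cor:main}
Let $L$ be as in Theorem \ref{thm:main}, for instance the cyclotomic $\bZ_p$-extension $\bQ_\infty$ of $\bQ$. Let $X/L$ be a smooth, proper, geometrically connected variety.
\begin{enumerate}
\item Every section of $\Gal_{L(X)}\to\Gal_L$ lies in a decomposition group of a rational place of $L(X)$. A section exists if and only if $X(L)\ne\emptyset$.
\item If $X$ is a curve, the set of conjugacy classes of sections of (\ref{eq:bir}) is the disjoint union of the packets of the points of $X(L)$.
\end{enumerate}
\end{cor}

Our concern is the case of infinite degree. Apart from $\bQ^\alg$, we know of no infinite algebraic extension of $\bQ$ over which (2) had been established. Several of the usual tools are missing over $\bQ_\infty$. For odd $p$ it has $p$-cohomological dimension $1$, so the $p$-part of the Brauer group and its reciprocity law are gone. Its absolute Galois group contains no Frobenius element of any number field. The finiteness theorems of Siegel and Shafarevich can also fail, see \cite{SV}.

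\subsection{A guide through the paper}
Section \ref{sec:local} attaches to $x\in F$ local values $x_w$ in almost all completions of $L$. A priori they are transcendental over the $q$-adic numbers. The central step is Section \ref{sec:descent1}, where we show that above an auxiliary prime $\ell$ they come from a finite layer of the tower. The input is the theorem of Washington and Friedman on class numbers. The use of parity there is modelled on Greenberg and Vatsal \cite{GV}.

Section \ref{sec:prym} replaces the Legendre family by a hypergeometric family with finite local monodromy, which disposes of infinite ramification. This is in the spirit of Darmon's Frey varieties \cite{Da} and Alp\"oge's work on effective Mordell \cite{Al}. The exponents form one of the standard quadruples of Aoki and Shioda \cite{AS}.

In Section \ref{sec:descent2} the associated Galois representations are descended to a number field, and in Section \ref{sec:mod} potential automorphy yields an abelian variety $B$. The application of modularity to Galois sections goes back to Helm and Voloch \cite{HV}. Section \ref{sec:tate} relates $B$ to one local fibre of the family. Tate's isogeny theorem is false over local fields, but dihedral inertia makes up for it. The proof ends in Section \ref{sec:end}.

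The method does not reach base fields with a complex place, nor sections of $\pi_1(X)$ that are not known to lift to the function field. For towers over nonabelian totally real fields we lack the class number theorem.

\subsection{} A \textbf{layer} of an algebraic extension of $\bQ$ is a subfield of finite degree. The completion of $L$ at a place $w$ is $L_w$, with ring of integers $\OO_w$ and residue field $\kappa_w$. For a finite set $S$ of primes, $\Gal_{L,S}$ is the maximal quotient of $\Gal_L$ unramified outside $S$ and $\infty$.

\subsection{} A representation is \textbf{strongly irreducible} if it is irreducible on every open subgroup. In dimension $2$ over $\bQ_p^\alg$ this means that its image in $\PGL_2$ is Zariski dense.

\section{Local points of a section}\label{sec:local}

\subsection{Section fields}
For a section field $F/L$ we identify $\Gal_F$ with $\Gal_L$. The field $L$ is algebraically closed in $F$, and $FL_1/L_1$ is a section field for every algebraic $L_1/L$. Kummer theory gives
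\begin{equation}\label{eq:kummer}
F^\ast=L^\ast\cdot(F^\ast)^n\qquad\text{for all }n\geq 1.
\end{equation}

\begin{lem}\label{lem:unique}
Let $F/L$ be a section field with $L\ne L^\alg$. There is at most one rational place, and it is henselian with divisible value group. It exists if $FL_1/L_1$ has a rational place for some Galois extension $L_1\neq L^\alg$ of $L$.
\end{lem}
\begin{pro}
The decomposition group of a rational place surjects onto $\Gal_L$, so it equals $\Gal_F$. Divisibility follows from (\ref{eq:kummer}). Two henselian valuations whose residue fields are not separably closed are comparable, see \cite{EP} Theorem 4.4.2, and comparable rational places are equal. By this uniqueness a rational place of $FL_1/L_1$ commutes with $\Gal(L_1/L)$, so it maps $F$ to $L\cup\{\infty\}$.
\end{pro}

\subsection{} By Lemma \ref{lem:unique} and Kronecker--Weber we may assume from now on that
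\[ L=\bQ(\mu_{N^\infty})\cap\bR\qquad\text{with $N$ even.}\]
Every prime has finitely many places of $L$ above it. For large layers $k$ the group $\Gal(L/k)$ is \textbf{pro-$N$}, meaning that only primes dividing $N$ occur in its order. If $w$ lies above $q\nmid N$, then $q$ is a uniformizer of $L_w$, the field $\kappa_w$ is infinite and quadratically closed, and $\Gal_{\kappa_w}\cong\prod_{p\nmid N}\bZ_p$. We fix a section field $F/L$.

\subsection{Localization}
Let $w$ lie above $q\nmid N$. Let $D_w\subset\Gal_L$ be a decomposition group with fixed field $L^h$, and put $F^h=FL^h$. The following adapts \cite{Ko} to an infinite residue field.

\begin{prop}\label{prop:local}
The inclusion $L^h\subset L_w$ extends to a place $F^h\to L_w\cup\{\infty\}$ with henselian valuation ring.
\end{prop}
\begin{pro}
For a prime $p\nmid Nq$, a $p$-Sylow subgroup of $\Gal_{F^h}=D_w$ has the form $\bZ_p\rtimes\bZ_p$. By Koenigsmann's criterion, \cite{EP} Theorem 5.4.3, a field with such a Sylow subgroup has a henselian valuation $\nu$ whose value group $\Lambda$ is not $p$-divisible. By (\ref{eq:kummer}) the restriction of $\nu$ to $L^h$ is nontrivial. It is henselian because $L^h$ is algebraically closed in $F^h$, so it equals $w$ by the theorem of F.~K.~Schmidt. Let $\OO$, $\mathfrak m$ and $\kappa$ be the ring, maximal ideal and residue field of $\nu$.

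We claim that $\nu(q)\notin q\Lambda$. Otherwise $q=eb^q$ with a unit $e$. Let $\chi$ be an unramified character of $D_w$ of order $q$. The class $(\chi,e)=(\chi,q)\in\rH^2(D_w,\mu_q)$ is nonzero. So $e$ is not a norm from the extension defined by $\chi$, and by Hensel's lemma $\bar e$ is not a $q$th power in $\kappa$. Then the elements $1+a^q\bar e$ with $a\in\kappa_w$ are distinct in $\kappa^\ast/(\kappa^\ast)^q$. But this group is generated by $\bar e$, by (\ref{eq:kummer}) and because $\kappa_w$ is perfect. As $\kappa_w$ is infinite, the claim follows.

Let $a\in\mathfrak m$ and write $1+a=cb^q$ with $c\in L^h$. By the claim $q$ divides $\ord_w(c)$, so we can arrange $c\equiv1\bmod q$. Then $b=1+\beta$ with $\beta\in\mathfrak m$, and $a\equiv\beta^q\bmod q\OO$. If $0<\nu(a)<\nu(q)$, this gives $\nu(a)\in q\Lambda$. The same would hold for $q/a$, against the claim. Hence $\mathfrak m=q\OO$. Now $1+a\equiv c\bmod q^2$, which shows $\kappa=\kappa_w$. Thus $\varprojlim\OO/q^n=\OO_w$, and $\OO[1/q]\to L_w$ is the required place.
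\end{pro}

We fix such a place for every $w\nmid N$. For a proper variety $Y/L$, a point $y\in Y(F)$ then has \textbf{local points} $y_w\in Y(L_w)$. If $y_w$ lies in an open subset $Y^0$ and $Y'\to Y^0$ is finite \'etale, then specialization identifies the geometric fibres over $y$ and $y_w$ as $D_w$-sets. So Tate modules and Kummer classes attached to $y$ restrict on $D_w$ to those attached to $y_w$.

\section{Descent of local points}\label{sec:descent1}

For the rest of the paper we fix a prime $\ell\geq7$ that does not divide $N$.

\subsection{Class groups}
\begin{thm}[Washington \cite{Wa}, Friedman \cite{Fr}]\label{thm:WF}
In the cyclotomic $\prod_{p\mid N}\bZ_p$-extension of a finite abelian extension of $\bQ$, the $\ell$-part of the class number stays bounded.
\end{thm}

\begin{lem}\label{lem:finite}
Let $S$ be a finite set of primes containing the divisors of $N\ell$, and let $\eta$ be the quadratic character of $\bQ(i)$.
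\begin{enumerate}
\item If $L_1/L$ is finite and $L_1/\bQ$ is abelian, then only finitely many characters $\Gal_{L_1,S}\to\bF_\ell$ are unramified above $\ell$.
\item The group $\rH^1(\Gal_{L,S},\mu_\ell\otimes\eta)$ is finite.
\end{enumerate}
\end{lem}
\begin{pro}
(1) There are finitely many places above $S$, and tame inertia is pro-cyclic. So it suffices to count everywhere unramified characters. These come from unramified characters of layers, and Theorem \ref{thm:WF} applies.

(2) This is the minus part of $\rH^1(\Gal_{L(i),S},\mu_\ell)$. By the Kummer sequence it is built from $\ell$-torsion in the $S$-class group and from the minus part of the $S$-units modulo $\ell$th powers. The former is finite by Theorem \ref{thm:WF}. As $L(i)$ is a union of CM fields not containing $\mu_\ell$, the dimension of the latter is at most the number of places above $S$.
\end{pro}

\subsection{The local points above $\ell$}
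\begin{prop}\label{prop:descent1}
For every $x\in F$ there is a layer $k$ of $L$ such that $x_w\in\bP^1(k_w)$ for all $w\mid\ell$.
\end{prop}
\begin{pro}
\emph{Step 1: an auxiliary curve.} After a M\"obius transformation over $L$ we have $x_w\in\ell\OO_w$ for all $w\mid\ell$. By (\ref{eq:kummer}) there is $c\in L^\ast$ such that the smooth projective curve
\[ Z:\quad y^\ell=c\cdot\frac{X^2+1}{X^2+1+\ell^2} \]
has a point $P\in Z(F)$ with $X(P)=x$. Let $J$ be its Jacobian and $P_\pm$ the points with $X=\pm i$. Let $S$ contain the divisors of $N\ell$ and the primes of bad reduction.

The function $h=(X-i)/(X+i)$ has divisor $\ell(P_+-P_-)$. The Weil pairing with $P_+-P_-$ is a Galois equivariant map
\[ \beta:J[\ell]\to\mu_\ell\otimes\eta .\]
With a suitable sign it sends the Kummer class of a divisor $\mathfrak d$ of degree $0$ to the class of $h(\mathfrak d)$.

Let $\zeta$ generate the covering group $\mu_\ell$. The group $J[1-\zeta]$ is generated by differences of ramification points. Hence the graded pieces $W$ of the $(1-\zeta)$-adic filtration of $J[\ell]$ become trivial over $L(\mu_\ell,i,\sqrt{1+\ell^2})$. This is an abelian field of degree prime to $\ell$ over $L$. By Lemma \ref{lem:finite}(1) the map
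\[ \loc:\rH^1(\Gal_{L,S},W)\to\bigoplus_{w\mid\ell}\rH^1(L_w,W) \]
has finite kernel.

\emph{Step 2: the layer.} Choose a layer $k\ni c$ so large that $\Gamma=\Gal(L/k)$ is pro-$N$, no place above $\ell$ splits in $L/k$, and $i\in k_w$ for all $w\mid\ell$. Enlarge it until $\Gamma$ acts trivially on the finite groups $\ker(\loc)$ and $\rH^0(L_w,W)$ for all $W$ and $w\mid\ell$, and on $\rH^1(\Gal_{L,S},\mu_\ell\otimes\eta)$.

A discrete $\Gamma$-module $Y$ of $\ell$-power exponent decomposes as $Y^\Gamma\oplus Y^\circ$, where $Y^\circ$ is generated by the elements $gy-y$. The functor $Y\mapsto Y^\circ$ is exact. On successive extensions of the modules $W$ we have $(\rH^0)^\circ=0$, globally and at $w\mid\ell$, so $(\rH^1)^\circ$ is left exact there. By d\'evissage $\loc$ is injective on $\rH^1(\Gal_{L,S},J[\ell^n])^\circ$ for all $n$.

\emph{Step 3: a local computation.} Suppose that $g\in\Gamma$ moves some $x_w$. Let $n\geq1$ be the minimum of the numbers $\ord_w(gx_w-x_w)$, and write
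\[ gx_w-x_w=\ell^{n-1}\ep_w,\qquad \ep_w\in\ell\OO_w .\]
The class of $\ep_w$ lies in $(\ell\OO_w/\ell^2\OO_w)^\circ$, and it is nonzero for some $w$.

The existence of $P_w$ shows that $c$ has an $\ell$th root in $L_w$. The substitution $y=c^{1/\ell}(1+\ell z)$ turns the equation of $Z$ into
\[ \ell^{-2}\big((1+\ell z)^\ell-1\big)=-(X^2+1+\ell^2)^{-1}, \]
whose left side is congruent to $z$ modulo $\ell$. Near the reduction of $P_w$ this is a smooth $\OO_w$-scheme with \'etale coordinate $X$. For $\ep\in\ell\OO_w$ let $P_w(\ep)$ be the unique $L_w$-point of $Z$ with $X=x_w+\ep$, and put $\Psi_w(\ep)=P_w(\ep)-P_w\in J(L_w)$.

By the N\'eron mapping property, $\Psi_w$ is given by power series over $\OO_w$ without constant term, with values in the formal group of the N\'eron model. As $\ell$ is an odd uniformizer, the logarithm identifies the points of this formal group with $(\ell\OO_w)^{\dim J}$. For $\ep\in\ell^m\OO_w$ we have $\log\Psi_w(\ep)\equiv\Psi_w'(0)\ep\bmod\ell^{m+1}$. Therefore
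\begin{equation}\label{eq:linear}
gP_w-P_w=\Psi_w(\ell^{n-1}\ep_w)\equiv\ell^{n-1}\Psi_w(\ep_w)\mod \ell^nJ(L_w).
\end{equation}
Let $\delta_w\in\rH^1(L_w,J[\ell])$ be the Kummer class of $\Psi_w(\ep_w)$. Then $\beta(\delta_w)$ is the class of
\[ h(x_w+\ep_w)/h(x_w)\equiv1+2i\ep_w\mod\ell^2 .\]
The group $(1+\ell\OO_w)/(1+\ell^2\OO_w)$ injects into $L_w^\ast/(L_w^\ast)^\ell$. So the component $\delta_w^\circ$ of $\delta_w$ satisfies $\beta(\delta_w^\circ)\ne0$ for some $w$.

\emph{Step 4: the contradiction.} Let $\xi$ be the Kummer class modulo $\ell^n$ of $2P-P_+-P_-\in J(F)$. At places outside $S$ it is the Kummer class of a local point, hence unramified. So $g\xi-\xi\in\rH^1(\Gal_{L,S},J[\ell^n])^\circ$. By (\ref{eq:linear}) its image with coefficients in $J[\ell^{n-1}]$ is killed by $\loc$, and thus vanishes by Step 2. Hence $g\xi-\xi$ comes from a class $\xi'\in\rH^1(\Gal_{L,S},J[\ell])^\circ$. By (\ref{eq:linear}) and left exactness, $\xi'$ localizes to $2\delta_w^\circ$. So $\beta(\xi')$ is a nonzero element of $\rH^1(\Gal_{L,S},\mu_\ell\otimes\eta)^\circ=0$, which is absurd.

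Thus $\Gamma$ fixes every $x_w$. Since $L_w/k_w$ is the completion of an unramified extension, $L_w^\Gamma=k_w$.
\end{pro}

\section{A family of Prym varieties}\label{sec:prym}

\subsection{Definition}
Put $E=\bQ(\mu_\ell)$, with maximal real subfield $E^+$, and put $M=LE$ and $M^+=LE^+$. Over $U=\bP^1-\{0,\pm1,\infty\}$ consider the smooth projective curves
\[ C_t:\quad y^\ell=\frac{z^2-t^2}{(z^2-1)^2}. \]
Let $A_t$ be the Prym variety of the involution $z\mapsto-z$. The $A_t$ form a polarized abelian scheme over $U_{\bZ[1/2\ell]}$. The group $\mu_\ell$ acts on $y$, which gives a Galois equivariant embedding of $E$ into the geometric endomorphism algebra. The Rosati involution $\dagger$ induces complex conjugation on $E$. For an embedding $\tau:\bQ^\alg\to\bQ_p^\alg$ we write
\[ V_\tau A_t=V_pA_t\otimes_{E\otimes\bQ_p,\tau}\bQ_p^\alg .\]

\begin{lem}\label{lem:family}
\begin{enumerate}
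\item For $t\in U(\bC)$, each eigenspace of $E$ on $\rH^1(A_t,\bC)$ has Hodge numbers $h^{1,0}=h^{0,1}=1$.
\item The local monodromy at each cusp of $U$ has finite order. At $t=0$ its eigenvalues over $E$ are $1$ and a primitive $\ell$th root of unity.
\item On each eigenspace the geometric monodromy is Zariski dense in $\PGL_2$.
\item Let $t\in U(K)$ for a field $K\supset E$. Then $\Gal_K$ acts on $V_\ell A_t$ through a pro-$\ell$ group, and an open subgroup acts on $\det_EV_pA_t$ by the cyclotomic character $\chi^\cyc$.
\end{enumerate}
\end{lem}
\begin{pro}
(1) The cover $C_t\to\bP^1$ has exponents $(1,1,-2,-2,2)$, and its quotient by the involution has exponents $(1,-2,1)$. Subtracting the two Chevalley--Weil formulas gives $\langle 2j/\ell\rangle+\langle-2j/\ell\rangle=1$ holomorphic differential in the $j$th eigenspace of the Prym variety.

(2) In the variables $z^2$ and $s=t^2$ the eigenspaces are the hypergeometric local systems with exponents $(\frac12,a,-2a,\frac12+a)$ at $(0,s,1,\infty)$, where $a=j/\ell\notin\bZ$. Put $e(x)=\exp(2\pi ix)$. The local monodromy at $s=0,1,\infty$ has roots of unity as eigenvalues, with ratios $e(\frac12+a)$, $e(-a)$ and $e(\frac12+2a)$, see \cite{DM}. At $s=0$ one eigenvalue is $1$. No ratio equals $1$, and (2) follows.

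(3) These local systems are irreducible, since no exponent is an integer. A proper irreducible algebraic subgroup of $\PGL_2$ with an element of order $\ell\geq7$ normalizes a torus, and its elements of order $>2$ lie in that torus. Here the generators have projective orders $2\ell$, $\ell$, $2\ell$, so this is impossible. Zariski density persists on the $t$-line.

(4) The $(1-\zeta)$-torsion of the Jacobian of $C_t$ is generated by differences of the five ramification points, which are rational. This gives the first assertion. By (1), the summand $\bigwedge^2_E\rH^1$ of $\rH^2(A_t,\bQ)$ has type $(1,1)$. So it consists of divisor classes, which gives the second.
\end{pro}

\subsection{Projective representations over real fields}
For $V=V_pA_t$, or $V=\rH_1(A_t,\bQ)$ if $t\in U(\bC)$, set
\begin{equation}\label{eq:Q}
Q(V)=\{\xi\in\End_E(V)\ :\ \xi+\xi^\dagger=\tr_E(\xi)\}.
\end{equation}
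This is the fixed algebra of the semilinear automorphism $\xi\mapsto(\tr_E\xi-\xi)^\dagger$ of order $2$. So it is a form of $\End_E(V)$ over $E^+$. It contains every Galois element that acts $E$-linearly with determinant $\chi^\cyc$.

If $t\in U(K)$ and $K\supset E^+$, then $\Gal_K$ acts $E^+$-linearly on $Q(V_pA_t)$ by conjugation. Extending scalars by $\tau$ we obtain
\[ \pi_\tau:\Gal_K\to\Aut\big(\End(V_\tau A_t)\big)=\PGL(V_\tau A_t). \]
On $\Gal_{KE}$ this is the projectivization of $V_\tau A_t$.

\subsection{Dihedral inertia}
Fix a place $v\mid\ell$ of $\bQ^\alg$, and let $I\subset\Gal_{M^+}$ be its inertia group. Thus $I=\Gal_K$, where from now on $K\supset L_v$ is the completed maximal unramified extension of $\bQ_\ell E^+$. If an abelian variety over $K$ has potentially good reduction, then $I$ acts on that reduction through a finite group of automorphisms. This induces the Galois action on the Tate modules prime to $\ell$, see \cite{ST}.

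\begin{prop}\label{prop:dihedral}
There is a nonempty open set $\Omega\subset U(L_v)$ with the following property. For $t\in\Omega$ the variety $A_t$ has potentially good reduction, and the image $\Phi$ of $I$ in the automorphisms of the reduction contains an $E$-linear element $\gamma$ such that
\begin{enumerate}
\item[(i)] the eigenvalues of $\gamma$ over $E$ are $1$ and a primitive $\ell$th root of unity,
\item[(ii)] the conjugacy class of $\gamma$ in $\Phi$ is $\{\gamma,\gamma^{-1}\}$.
\end{enumerate}
In particular, for $\tau$ above $p\ne\ell$ the group $\pi_\tau(I)$ is dihedral of order divisible by $2\ell$. It fixes only the scalars in $\End(V_\tau A_t)$, and its centralizer in $\PGL_2$ has order $2$.
\end{prop}
\begin{pro}
After the base change $t=s^\ell$ the family extends over $s=0$. The covering group $\mu_\ell$ acts on the fibre $A_0$ through the local monodromy $\gamma_0$. So $A_0$ has complex multiplication by $E[\gamma_0]=E\times E$. It therefore has potentially good reduction, and so do all $v$-adically nearby fibres.

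On a small disc around $s=0$ the $3$-torsion is constant, equivariantly for $\mu_\ell$. Hence for small $t\in L_v^\ast$ the module $A_t[3]$ is the twist of $A_0[3]$ by the $\mu_\ell$-torsor of $\ell$th roots of $t$. The infinite group $L_v^\ast/(L_v^\ast)^\ell\cong\bZ/\ell\times\kappa_v$ injects into its analogue for the completed maximal unramified extension. So only finitely many classes die in $K(\mu_\ell,A_0[3])$. Let $\Omega$ consist of the small elements of a class that survives.

For $t\in\Omega$ the image of $I$ in $\Aut(A_t[3])$ is generated by $\gamma_0$ and the image of $I$ in $\Aut(A_0[3])$. The group $I$ acts on $\langle\gamma_0\rangle=\mu_\ell$ through a surjection onto $\{\pm1\}$. Finally the finite group $\Phi$ injects into $\Aut(A_t[3])$, and $\ell$th roots of unity are distinct modulo $3$. So the lift $\gamma$ of $\gamma_0$ satisfies (i) and (ii).
\end{pro}

\section{Descent of Galois representations}\label{sec:descent2}

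Let $t\in F-L$. The Tate modules $V_p=V_pA_t$ are representations of $\Gal_F=\Gal_L$. The $V_\tau=V_\tau A_t$ are representations of $\Gal_M$, and $\pi_\tau$ is defined on $\Gal_{M^+}$.

\subsection{Finite ramification}
\begin{lem}\label{lem:system}
The $V_\tau$ form a system in the sense of Appendix \ref{app}. In particular each of them ramifies at only finitely many primes.
\end{lem}
\begin{pro}
Let $n$ be a common multiple of the orders of the local monodromies. By (\ref{eq:kummer}) there are $c_e\in L^\ast$, for $e=0,\pm1$, such that $c_e(t-e)$ has an $n$th root in $F$. These roots generate over $L(t)$ the function field of a smooth projective curve $Y/L$, which comes with a point $y\in Y(F)$. All ramification indices of $Y$ above the cusps of $U$ are divisible by $n$. So the family extends to an abelian scheme over $Y$, and then over a proper model of $Y$ over the $S$-integers of a layer. Each local point $y_w$ outside $S$ is an integral point of this model. Its reduction is defined over a finite field, and the fibre there supplies the Frobenius eigenvalues required in Appendix \ref{app}.
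\end{pro}

\subsection{Descent at $\ell$}
\begin{prop}\label{prop:descent2}
Assume $t_w\in U(L_w)$ for all $w\mid\ell$. Then the $E$-linear representation $\rho$ of $\Gal_M$ on $V_\ell$ extends to $\Gal_k$ for a layer $k$ of $M$.
\end{prop}
\begin{pro}
By Lemmas \ref{lem:family}(4) and \ref{lem:system}, $\rho$ factors through the maximal pro-$\ell$ quotient $G=\Gal(\tilde M/M)$ of some $\Gal_{M,S}$. Let $\bar G$ be the Frattini quotient of $G$ modulo the decomposition groups above $\ell$. It is finite by Lemma \ref{lem:finite}(1).

Choose a layer $k\supset E$ such that $\Gamma=\Gal(M/k)$ is pro-$N$, acts trivially on $\bar G$, and fixes each place $w\mid\ell$ of $M$. By Proposition \ref{prop:descent1} we can also achieve $t_w\in k_w$. By Schur--Zassenhaus $\Gal(\tilde M/k)=G\rtimes\Gamma$, and all complements are conjugate. A decomposition group above $w$ surjects onto $\Gamma$, so it contains a complement. For a suitable prolongation of $w$ it therefore has the form $G_w\rtimes\Gamma$, with our fixed complement $\Gamma$.

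The representation $\rho|_{G_w}$ extends to $G_w\rtimes\Gamma$, namely as the Tate module of $A_{t_w}/k_w$. This extension has pro-$\ell$ image by Lemma \ref{lem:family}(4), so it kills $\Gamma$. Thus
\begin{equation}\label{eq:inv}
\rho(g\sigma g^{-1})=\rho(\sigma)\qquad\text{for all }g\in\Gamma
\end{equation}
holds for $\sigma\in G_w$. It holds trivially for $\sigma$ in the fixed group $G^\Gamma$. As the action is coprime, $G^\Gamma$ surjects onto $\bar G$. Hence $G^\Gamma$ and the $G_w$ generate $G$, and (\ref{eq:inv}) holds for all $\sigma\in G$. We extend $\rho$ by letting $\Gamma$ act trivially.
\end{pro}

\subsection{Change of prime}
\begin{cor}\label{cor:descent3}
In the situation of Proposition \ref{prop:descent2}, let $\tau$ lie above $p\nmid N$ and let $V_\tau$ be strongly irreducible. Then $\pi_\tau$ extends to $\Gal_k$ for a layer $k$ of $M^+$.
\end{cor}
\begin{pro}
Choose an open subgroup $H\subset\Gal_M$, normal in $\Gal_\bQ$, that acts trivially on $A_t[p]$. Choose a layer $k$ of $M^+$ such that $V_\ell$ extends to $\Gal_{kE}$. For $g\in\Gal_{kE}$, the system $(V_\tau)$ and its conjugate by $g$ have isomorphic members above $\ell$. By Proposition \ref{prop:compat}, the representation $V_\tau|_H$ is isomorphic to its conjugate. So $H\cap\ker(\pi_\tau)$ is normalized by $\Gal_{kE}$. It is also normalized by $\Gal_{M^+}$, hence by $\Gal_k$.

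Let $G$ be the quotient of $\Gal_k$ by this subgroup and $G'$ the image of $\Gal_{M^+}$. Then $G'$ is a compact $p$-adic Lie group and $G/G'$ is virtually pro-$N$. Schur--Zassenhaus, applied to an open subgroup of $G$, gives a pro-$N$ subgroup $\Gamma$ with $\Gamma\cap G'=1$ and $G'\Gamma$ open. Since $G'$ is finitely generated and virtually pro-$p$, the group $\Aut(G')$ is virtually pro-$p$. After shrinking $\Gamma$ we thus have $G'\Gamma=G'\times\Gamma$, and we extend $\pi_\tau$ trivially on $\Gamma$.
\end{pro}

\section{Modularity}\label{sec:mod}

\subsection{Admissible parameters}
Fix a prime $r\equiv1\bmod\ell$ not dividing $N$ and an embedding $\tau_0$ above $r$. Then $\tau_0(E)\subset\bQ_r$, so $V_{\tau_0}$ is defined over $\bQ_r$. By Lemma \ref{lem:family}(3), the closure of the geometric monodromy group contains an open subgroup of $\SL_2(\bQ_r)$. It therefore meets the open set $\Sigma\subset\GL_2(\bZ_r)$ of matrices $\equiv1\bmod r$ with irreducible characteristic polynomial. By Chebotarev's theorem for $U_{\bZ[\mu_\ell,1/N\ell r]}$, there is a closed point $\bar t$ with prime residue field $\bF_{q_0}$ whose Frobenius lies in $\Sigma$.

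We call $t\in F-L$ \textbf{admissible} if
\begin{itemize}
\item[(a)] $t_w\in U(L_w)$ for all $w\mid\ell$, and $t_v\in\Omega$,
\item[(b)] $t_w\in U(\OO_w)$ for all $w\mid r$,
\item[(c)] $t_w$ reduces to $\bar t$ for all $w\mid q_0$.
\end{itemize}
These are nonempty open conditions at finitely many places.

\begin{lem}\label{lem:big}
For admissible $t$ the representation $V_{\tau_0}$ is strongly irreducible.
\end{lem}
\begin{pro}
Otherwise, by Proposition \ref{prop:dihedral}, the image of $\pi_{\tau_0}$ normalizes the maximal torus containing $\gamma$, which is split over $\bQ_r$. By (c), and because $r\nmid N$, the image of $\Gal_M$ contains a positive power of the Frobenius at $\bar t$. This power lies in $\Sigma$. Its projective order exceeds $2$, so it belongs to the split torus, a contradiction.
\end{pro}

\subsection{An abelian variety over a number field}
We use the following combination of known results.

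\begin{thm}\label{thm:FM}
Let $k$ be a totally real field of finite degree, $r\geq7$ a prime, and $\rho:\Gal_k\to\GL_2(\bQ_r^\alg)$ a strongly irreducible, totally odd and finitely ramified representation. Assume that
\begin{itemize}
\item[(i)] $\rho$ is potentially crystalline above $r$, with Hodge--Tate weights $\{0,1\}$ for every embedding,
\item[(ii)] the reduction of $\rho$ is irreducible on $\Gal_{k(\mu_r)}$,
\item[(iii)] $\rho$ is irreducible on the decomposition group $D_v$ of a finite place $v\nmid r$ of $\bQ^\alg$.
\end{itemize}
Then there are a finite extension $k'/k$ with $D_v\subset\Gal_{k'}$, an abelian variety $B/k'$, and a field $E_B\subset\End^0(B)$ of degree $\dim B$, such that $\rho|_{\Gal_{k'}}$ is one of the eigenspaces of $E_B$ on $V_rB\otimes\bQ_r^\alg$.
\end{thm}
\begin{pro}
By \cite{GK} Lemma 4.4.1, condition (i) implies that $\rho$ is potentially diagonalizable. So \cite{BLGGT} Theorem C makes $\rho$ automorphic over a finite, totally real Galois extension $k''/k$. Let $k'$ be the decomposition field of $v$ in $k''$. As $k''/k'$ is solvable, $\rho$ is automorphic over $k'$ by \cite{BLGGT} Lemma 2.2.2. The Hilbert newform has parallel weight $2$, and it is supercuspidal at $v$ by (iii) and local-global compatibility \cite{Ca,Ta}. It therefore transfers to a Shimura curve over $k'$, whose Jacobian provides $B$, see \cite{Ca}.
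\end{pro}

\begin{prop}\label{prop:B}
Let $t$ be admissible. There are a finite extension $k'/\bQ$ with $I\subset\Gal_{k'}$ and an abelian variety $B/k'$ with an action of a field $E_B\subset\bQ^\alg$ of degree $\dim B$, such that $V_{\tau_0}B\cong V_{\tau_0}$ on an open subgroup of $\Gal_L$.
\end{prop}
\begin{pro}
By Lemma \ref{lem:big} and Corollary \ref{cor:descent3}, $\pi_{\tau_0}$ extends to $\Gal_k$ for a layer $k$ of $M^+$. The pairs $(\sigma,g)$, where $g\in\GL_2(\bQ_r^\alg)$ lifts $\pi_{\tau_0}(\sigma)$ and has determinant $\chi^\cyc(\sigma)$, form a central extension of $\Gal_k$ by $\{\pm1\}$. By Tate's theorem $\rH^2(\Gal_k,\bQ/\bZ)=0$, it has a character $\phi$ of finite order with $\phi(-1)=-1$. Then $\rho(\sigma)=\phi(\sigma,g)^{-1}g$ is a lift of $\pi_{\tau_0}$. By Lemma \ref{lem:family}(4) it agrees with $V_{\tau_0}$ on an open subgroup of $\Gal_M$.

We check the hypotheses of Theorem \ref{thm:FM}. The extension $M/k$ is unramified outside $N\ell$, so $\rho$ is finitely ramified by Lemma \ref{lem:system}. Condition (i) depends only on open subgroups of the inertia groups above $r$. It therefore follows from (b) and Lemma \ref{lem:family}(1). The group $I$ lies in $\Gal_{k(\mu_r)}$, and its projective image contains a dihedral group of order $2\ell$, which is prime to $r$. This gives (ii) and (iii).

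Let $c$ be a complex conjugation. It lies in $\Gal_{M^+}$, and its fixed field in $F^\alg$ is real closed. In that ordered field $t$ lies in one of the four intervals bounded by the cusps. So $c$ has the same class in $\pi_1(U_{M^+})$ as complex conjugation at a real point $t'$ of that interval. On $Q(\rH_1(A_{t'},\bQ))$ the latter acts as an $E^+$-linear automorphism that interchanges the Hodge types $(1,-1)$ and $(-1,1)$. Hence $\pi_{\tau_0}(c)\ne1$, and $\rho$ is odd.

Now apply Theorem \ref{thm:FM}, and embed $E_B$ in $\bQ^\alg$ so that $\rho$ is the eigenspace for $\tau_0$.
\end{pro}

\section{Algebraicity of a local point}\label{sec:tate}

Let $t$ be admissible and $B$ as in Proposition \ref{prop:B}. Put $G=\Gal_{M^+k'}$, which contains $I$. We regard $A=A_{t_v}$ and $B$ as abelian varieties over $K$, so that $V_p|_I=V_pA$.

\subsection{Comparison of Tate modules}
Let $R_p$ be the commutant in $\End(V_pB)$ of the geometric endomorphisms of $B$. Its dimension does not depend on $p$.

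\begin{lem}\label{lem:iota}
Let $p\nmid N$, and let $H$ be a sufficiently small open normal subgroup of $G$. For all $\tau$ above $p$, the representations $V_\tau B$ and $V_\tau$ of $H$ are isomorphic and strongly irreducible. Moreover $H$ spans both $R_p$ and $Q(V_p)$, and there is a $G$-equivariant isomorphism of algebras
\[ \iota_p:R_p\xrightarrow{\ \sim\ }Q(V_p) \]
that matches the two actions of each element of $H$.
\end{lem}
\begin{pro}
The image of $G$ in $\GL(V_pB)$ is open in that of $\Gal_{k'}$, because the quotient is virtually pro-$p$ and virtually pro-$N$. So Faltings' theorems on semisimplicity and endomorphisms apply to $H$, and $H$ spans $R_p$. By Lemma \ref{lem:big} the geometric $E_B$-linear endomorphism algebra of $B$ is $E_B$. Hence every $V_\tau B$ is strongly irreducible. By Proposition \ref{prop:compat} it has the same trace on $H$ as $V_\tau$, so the two are isomorphic.

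Thus $\bQ_p[H]$ has the same kernel on $V_pB$ as on $V_p$. With Lemma \ref{lem:family}(4) we obtain a $G$-equivariant injection $\iota_p$. It is surjective provided that $V_\tau|_H\cong V_{\tau'}|_H$ implies $\tau=\tau'$ on $E^+$.

An $H$-equivariant algebra isomorphism $\End(V_\tau)\cong\End(V_{\tau'})$ is unique by Zariski density, hence $G$-equivariant. For $p\ne\ell$, the element $\gamma$ has eigenvalues $1,1,\tau(\zeta),\tau(\zeta)^{-1}$ on $\End(V_\tau)$, for a fixed primitive $\ell$th root of unity $\zeta$. These determine $\tau$ on $E^+$. For $p=\ell$, surjectivity now follows by comparing dimensions.
\end{pro}

\subsection{The special fibres}
By Lemma \ref{lem:iota} for $p=r$, the variety $B$ has potentially good reduction along with $A$. Let $\bar A$ and $\bar B$ be the reductions over $\bF_\ell^\alg$, with their actions of $I$.

\begin{lem}\label{lem:ss}
The varieties $\bar A$ and $\bar B$ are supersingular.
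\end{lem}
\begin{pro}
Let $\varphi$ be the Frobenius of either variety over a sufficiently large finite field. It commutes with $I$. For $\bar B$ it lies in $R_r$. For $\bar A$ it lies in $Q(V_r)$, since the divisor classes in the proof of Lemma \ref{lem:family}(4) specialize.

Both Rosati involutions send $\sigma\in H$ to $\chi^\cyc(\sigma)\sigma^{-1}$, so $\iota_r$ respects them. By Proposition \ref{prop:dihedral} the $I$-invariants of $Q(V_r)$ form its centre $E^+\otimes\bQ_r$, on which $\dagger$ is trivial. In both cases $\varphi^2=\varphi\varphi^\dagger$ is therefore an integer.
\end{pro}

Consequently $\Hom^0(\bar B,\bar A)\otimes\bQ_p$ is the space of all linear maps of rational Tate modules if $p\ne\ell$, and of all maps of isocrystals if $p=\ell$. The same holds for endomorphisms.

Define $Q_A\subset\End^0_E(\bar A)$ by the equation in (\ref{eq:Q}), with $\tr_E$ the reduced trace. Let $Q_B\subset\End^0(\bar B)$ be the commutant of the geometric endomorphisms of $B$. These are $\bQ$-algebras with an action of $I$. For $p\nmid N\ell$ we have $Q_A\otimes\bQ_p=Q(V_p)$ and $Q_B\otimes\bQ_p=R_p$.

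For $p=\ell$, choose a finite Galois extension $K'/K$ with $\Gal_{K'}\subset H$, over which $A$ and $B$ have good reduction and all their endomorphisms are defined. Put
\[ \bD(W)=(W\otimes B_{\rm cris})^{\Gal_{K'},\,\varphi=1}. \]
This is an exact tensor functor on those crystalline representations whose isocrystal has slope $0$. By Lemma \ref{lem:ss} it takes $\Hom(V_\ell B,V_\ell A)$ to $\Hom^0(\bar B,\bar A)\otimes\bQ_\ell$, compatibly with $I$, and likewise for endomorphisms. We obtain an $I$-equivariant isomorphism
\[ \bD(\iota_\ell):Q_B\otimes\bQ_\ell\xrightarrow{\ \sim\ }Q_A\otimes\bQ_\ell .\]

\begin{lem}\label{lem:rational}
The isomorphism $\bD(\iota_\ell)$ comes from an isomorphism $\iota:Q_B\to Q_A$.
\end{lem}
\begin{pro}
Let $T$ be the $\bQ$-scheme of $I$-equivariant algebra isomorphisms $Q_B\to Q_A$. Geometrically $Q_A$ is a product of matrix algebras indexed by the embeddings of $E^+$. An $I$-equivariant automorphism preserves each factor, because the eigenvalues of $\gamma$ distinguish the factors. On each factor there are two such automorphisms by Proposition \ref{prop:dihedral}.

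So $T$ is a torsor under the Weil restriction of $\bZ/2$ from $E^+$ to $\bQ$, and is classified by an element $d\in(E^+)^\ast$ modulo squares. For every $p\nmid N\ell$ it has the $\bQ_p$-point $\iota_p$. Hence $d$ is a square at almost all places, so it is a square and $T$ is trivial. As $E^+$ has only one place above $\ell$, both $T(\bQ)$ and $T(\bQ_\ell)$ have two elements. So they coincide.
\end{pro}

\subsection{Lifting a homomorphism}
\begin{prop}\label{prop:alg}
Let $t$ be admissible. Then $t_v$ lies in $\bQ^\alg$. Moreover there are $\tau,\tau'$ above $r$ such that $V_\tau A_t$ and $V_{\tau'}A_{t_v}$ are projectively isomorphic representations of $\Gal_{M(t_v)}$.
\end{prop}
\begin{pro}
By Lemma \ref{lem:iota} the space $\mathcal H=\Hom_H(V_\ell B,V_\ell)$ is nonzero. It consists of the linear maps $f$ with $f\xi=\iota_\ell(\xi)f$ for all $\xi\in R_\ell$. The group $\Gal_{K'}$ acts trivially on it, so Lemma \ref{lem:rational} gives
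\[ \mathcal H=\bD(\mathcal H)=\big\{f\in\Hom^0(\bar B,\bar A)\ :\ f\xi=\iota(\xi)f\text{ for all }\xi\in Q_B\big\}\otimes\bQ_\ell .\]
By Tate's theorem on $\ell$-divisible groups, the elements of $\mathcal H$ are, up to denominators, maps $B[\ell^\infty]\to A[\ell^\infty]$ over the integers of $K'$. Hence some nonzero homomorphism $\bar B\to\bar A$ lifts on $\ell$-divisible groups. By Serre--Tate and Grothendieck's existence theorem it lifts to a nonzero homomorphism $B\to A_{t_v}$ over $K'$.

If $t_v$ were transcendental over $\bQ$, the geometric generic fibre of our family would have an isogeny factor defined over $\bQ^\alg$. This contradicts Lemma \ref{lem:family}(3). So $t_v$ is algebraic, and the homomorphism is defined over $\bQ^\alg$.

On an open subgroup of $\Gal_L$ it identifies one of the irreducible representations $V_\tau B\cong V_\tau A_t$ with some $V_{\tau'}A_{t_v}$. We may take this subgroup normal in $\Gal_{M(t_v)}$. The induced projective isomorphism is unique by Zariski density, hence equivariant for all of $\Gal_{M(t_v)}$.
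\end{pro}

\section{The rational place}\label{sec:end}

\begin{prop}\label{prop:value}
For every $x\in F$ there is $\alpha\in\bP^1(L)$ with $x_w=\alpha$ for almost all $w$.
\end{prop}
\begin{pro}
We may assume $x\notin L$. By weak approximation there is $f\in\PGL_2(L)$ such that $f(x)$ is admissible. By Proposition \ref{prop:alg} the point $\alpha=x_v$ is algebraic. Note that $\alpha$ does not depend on $f$.

Let $M'$ be the Galois closure of $M(\alpha)/L$. Let $u$ be a place of $M'$ above a prime $q\nmid N\ell rq_0$ that is unramified in $M'$, and let $w$ be its restriction to $L$. We claim that $x_w=\alpha$ in $\bP^1(M'_u)$.

Suppose not, and let $n$ be the order of the local monodromy at $\infty$. There is $f\in\PGL_2(L_w)$ with
\[ \ord_u f(x_w)=1\qquad\text{and}\qquad\ord_u f(\alpha)=-n. \]
Indeed, once both points are finite we can take $X\mapsto q+q^m(X-x_w)$ for a suitable $m\in\bZ$. These conditions are open. By weak approximation we may therefore assume that $f\in\PGL_2(L)$ and that $f(x)$ is admissible.

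By Abhyankar's lemma, the inertia group at $u$ acts on $V_rA_{f(x)}$ as the group generated by the local monodromy at $0$. By Lemma \ref{lem:family}(2) this action is not scalar on any $V_\tau A_{f(x)}$. On $V_rA_{f(\alpha)}$ it acts through the $n$th power of the local monodromy at $\infty$, that is, trivially. This contradicts Proposition \ref{prop:alg} and proves the claim.

The claim holds for all places $u$ above a given $w$. So all conjugates of $\alpha$ over $L$ are equal, and $\alpha\in\bP^1(L)$.
\end{pro}

\begin{pro}[Proof of Theorem \ref{thm:main}]
Consider the map $x\mapsto\alpha$ of Proposition \ref{prop:value}. On any finite subset of $F$ it agrees with the place $x\mapsto x_w$ for some $w$. So it is a place, and it is the identity on $L$. Lemma \ref{lem:unique} gives the remaining assertions.
\end{pro}

\begin{pro}[Proof of Corollary \ref{cor:main}]
Apply Theorem \ref{thm:main} to the fixed field $F$ of a section. The rational place is henselian, so the section fixes its prolongation to $F^\alg$. Its centre on $X$ is a rational point. Conversely, local coordinates at a rational point embed $L(X)$ in a field of iterated Puiseux series, which is a section field. This proves (1).

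Let $X$ be a curve. A section that is cuspidal at a prolongation $\tilde x$ of a rational point gives a rational place of $F$, so it determines $\tilde x$ by Lemma \ref{lem:unique}. Hence distinct packets are disjoint. Moreover, two sections at $\tilde x$ that are conjugate under $\Gal_{L^\alg(X)}$ are conjugate under the inertia group of $\tilde x$. This proves (2).
\end{pro}

\appendix

\section{Compatible systems without Frobenius elements}\label{app}

\subsection{Definition}
Let $L_1/L$ be finite. A \textbf{system} over $L_1$ is a family of continuous $2$-dimensional $\bQ_p^\alg$-representations $V_\tau$ of $\Gal_{L_1}$, indexed by the embeddings $\tau:\bQ^\alg\to\bQ_p^\alg$ with $p\nmid N$, that has the following property.

For almost all primes $q$ and all places $u\mid q$ of $\bQ^\alg$ there is an unordered pair $\theta_u$ of elements of $(\text{algebraic $q$-units})\otimes\bQ$ such that, for all $\tau$ above $p\neq q$,
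\begin{itemize}
\item[(i)] $V_\tau$ is unramified at $u$,
\item[(ii)] if $\sigma\in D_u\cap\Gal_{L_1}$ induces the $a$th power of the Frobenius of $\bF_q$, where $a\in\hat\bZ$, then the logarithms of its eigenvalues on $V_\tau$ are $a_p\cdot\log\tau(\theta_u)$.
\end{itemize}

Suppose that on $D_u$ the $V_\tau$ are the eigenspaces of a field of endomorphisms on the Tate modules of an abelian variety with good reduction. If the reduction is defined over $\bF_{q^m}$ and has Frobenius eigenvalues $\alpha,\beta$ over that field of endomorphisms, then $\theta_u=\{\alpha^{1/m},\beta^{1/m}\}$ will do. This applies to the representations of Lemma \ref{lem:system} and to the $V_\tau B$. The conjugate of a system by an element of $\Gal_\bQ$ is again a system.

\subsection{Independence of the prime}
\begin{prop}\label{prop:compat}
Let $(V_\tau)$ and $(V'_\tau)$ be systems. Assume that for one embedding the two members have the same trace on some open subgroup. Let $\tau$ be any embedding above $p\nmid N$, and let $H$ be an open subgroup that acts trivially modulo $p$ on lattices in $V_\tau$ and $V'_\tau$. Then $V_\tau$ and $V'_\tau$ have the same trace on $H$.
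\end{prop}
\begin{pro}
For any $p\nmid N$, every open subgroup of $D_u\cap\Gal_{L_1}$ contains an element with $a_p\ne0$. Moreover the $p$-adic logarithm is injective on units modulo torsion. So the assumption gives $\theta_u=\theta'_u$ above almost all $q$.

The eigenvalues of elements of $H$ are $\equiv1\bmod p$, and as $p$ is odd they are determined by their logarithms. So the traces agree on the groups $H\cap D_u$. It remains to see that the union of these groups is dense in the image of $H$ on $V_\tau\oplus V'_\tau$, which is a pro-$p$ group.

A finite $p$-quotient of $H$ extends to $\Gal_k$, where $k$ is a layer of the fixed field of $H$ such that $H$ is normal in $\Gal_k$ with pro-$N$ quotient. By Chebotarev each element of the finite quotient is the image of a Frobenius element of $\Gal_k$ above an arbitrarily large prime. The pro-$p$ component of that Frobenius element has the same image and lies in $H\cap D_u$.
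\end{pro}

\end{document}
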